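\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Ising model with weak competing interactions:\\
continuity of the phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising model on $\Z^d$, $d\geq 3$, whose nearest-neighbor ferromagnetic
Hamiltonian is perturbed by a translation-invariant finite-range interaction $V$ that is
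even in the spins. The perturbation may contain antiferromagnetic couplings and many-spin
couplings of either sign, and it may break every reflection symmetry of the lattice.

For $V=0$ the phase transition is known to be continuous. Universality predicts the same
for all small $V$, but the classical proofs rest on ferromagnetism and reflection positivity,
both of which an arbitrarily small $V$ can destroy.

We prove the prediction. For small $V$ the \emph{energy density} and the \emph{spontaneous
magnetization} are continuous at every temperature, there are at most two ergodic periodic
Gibbs measures in zero field and exactly one in non-zero field, and the high-temperature
phase ends with a divergent susceptibility. We view two copies of the model as a four-state
clock model and show that its Boltzmann weight has non-negative Fourier coefficients, with
room to spare. This room lets us transfer the positivity to \emph{every} periodic Gibbs
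measure, where it is incompatible with a first-order transition.
\end{abstract}


\section{Introduction and main theorem}
\label{S1}

The order of the phase transition of the ferromagnetic Ising model is by now well
understood; see \cite{DC} for a survey. According to the universality hypothesis, it should
not change when the Hamiltonian is modified slightly in a way that respects the spin-flip
symmetry. In three and more dimensions this has been an open problem for modifications that
are not ferromagnetic: to our knowledge, even a jump of the energy density has not been ruled
out. The purpose of this paper is to solve this problem for all finite-range modifications.

The model and the earlier results are described in Section~\ref{S1.1}, and the theorem is
stated in Section~\ref{S1.2}. Section~\ref{S1.3} introduces the doubled model on which the proof
is built. In Section~\ref{S1.4} we comment on the scope of the theorem and on the method.


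\subsection{Perturbed Ising model}
\label{S1.1}

Fix $r\in\N$ and put $B=\{0,\ldots,r\}^d$. Let $V\colon\{-1,1\}^B\to\R$ satisfy
\begin{equation}
\label{even}
V(-\sigma)=V(\sigma),
\end{equation}
and let $V_x$ be its translate to $x+B$. The Hamiltonian is
\begin{equation}
\label{ham}
H(\sigma)=-\sum_{\{x,y\}}\sigma_x\sigma_y-\sum_x V_x(\sigma)-h\sum_x\sigma_x,
\qquad \sigma_x\in\{-1,1\},
\end{equation}
where the first sum runs over nearest-neighbor edges and $h\in\R$. We write
$\sigma_A=\prod_{x\in A}\sigma_x$, and call the expectation of $\sigma_A$ an even or odd
correlation according to the parity of $|A|$.

Let $\mu_L\propto e^{-\beta H}$ be the model on the torus $\T_L=(\Z/L\Z)^d$, $L\geq r+2$, and let
$p(\beta,h)=\lim_{L\to\infty}L^{-d}\log\sum_\sigma e^{-\beta H(\sigma)}$ be the pressure. A Gibbs
measure on $\Z^d$ is \emph{$\ell$-periodic} (\emph{$\ell$-ergodic}) when it is invariant
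(ergodic) under the translations in $\ell\Z^d$, and \emph{periodic} when it is $\ell$-periodic
for some $\ell\in\N$. The \emph{spontaneous magnetization} and the \emph{critical point} are
\begin{equation}
\label{mdef}
m(\beta)=\max_\mu\,\mu(\sigma_0),\qquad \beta_c=\inf\{\beta>0\colon m(\beta)>0\},
\end{equation}
where $\mu$ runs over the translation-invariant Gibbs measures at $(\beta,0)$. Equivalently,
$\beta m(\beta)$ is the right derivative of $h\mapsto p(\beta,h)$ at $0$.

The earlier results closest to ours are these.
\begin{itemize}
\item[(1)]
For $V=0$ one has $m(\beta_c)=0$. This is due to Yang \cite{Y} for $d=2$, to Aizenman and
Fern\'andez \cite{AF} for $d\geq 4$, and to Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}
for $d=3$. The last two proofs combine random currents with the infrared bound \cite{FSS}.
\item[(2)]
For ferromagnetic pair interactions the translation-invariant Gibbs measures at $h=0$ are the
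mixtures of the plus and the minus state, so that the energy density is continuous. Lebowitz
\cite{L77} proved this for all but countably many $\beta$, Bodineau \cite{B} for
$\beta\neq\beta_c$, and Raoufi \cite{R} for all $\beta$.
\item[(3)]
For small $V$ of arbitrary sign, the theories of Dobrushin and of Pirogov and Sinai cover high
and low temperatures (see \cite{FV,G}). The critical point has been reached in $d=2$, by
perturbing around the exact solution; see \cite{GGM} and the recent preprint \cite{O}.
\end{itemize}


\subsection{Main theorem and examples}
\label{S1.2}

\begin{theorem}
\label{main}
For all $d\geq 3$ and $r\in\N$ there is an $\varepsilon=\varepsilon(d,r)>0$ such that the
following hold whenever $V$ satisfies \eqref{even} and $\|V\|_\infty\leq\varepsilon$.
\begin{itemize}
\item[{\rm (a)}]
For every $\beta>0$, the periodic Gibbs measures at $h=0$ are the convex combinations of a
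translation-invariant ergodic measure $\mu^+_\beta$ and its spin-flip $\mu^-_\beta$. Here
$\mu^+_\beta(\sigma_0)=m(\beta)$, and $\mu^+_\beta=\mu^-_\beta$ if and only if $m(\beta)=0$.
For $h\neq 0$ there is exactly one periodic Gibbs measure.
\item[{\rm (b)}]
The function $\beta\mapsto p(\beta,0)$ is continuously differentiable on $(0,\infty)$.
\item[{\rm (c)}]
The maps $\beta\mapsto m(\beta)$ and $\beta\mapsto\mu^+_\beta$ are continuous on $(0,\infty)$,
the latter in the weak topology. Moreover, $0<\beta_c<\infty$ and $m(\beta_c)=0$.
\item[{\rm (d)}]
There is a $\beta_*\in(0,\beta_c]$ such that $G_\beta(x)=\mu^+_\beta(\sigma_0\sigma_x)$ decays
exponentially in $x$ for every $\beta<\beta_*$, while the susceptibility
$\chi(\beta)=\sum_xG_\beta(x)$ satisfies
$\liminf_{\beta\uparrow\beta_*}(\beta_*-\beta)\chi(\beta)>0$.
\end{itemize}
\end{theorem}

\begin{example}
\label{ex}
{\rm Let $e_1,\ldots,e_d$ be the unit vectors. For small $|\kappa|$ the theorem covers:\\
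(e1) $V=-\kappa\,\sigma_0\sigma_{2e_1}$, the axial next-nearest-neighbor Ising (ANNNI) model \cite{S}.\\
(e2) $V=-\kappa\sum_{i<j}(\sigma_0\sigma_{e_i+e_j}+\sigma_{e_i}\sigma_{e_j})$, the $J_1$--$J_2$ model.\\
(e3) $V=\kappa\sum_{i<j}\sigma_0\sigma_{e_i}\sigma_{e_j}\sigma_{e_i+e_j}$, the Ising model with a
plaquette interaction.}
\end{example}

\noindent
The first two models are frustrated when $\kappa>0$. Their random-current weights then take both
signs, and the hypotheses of the Griffiths and FKG inequalities fail.


\subsection{Definitions}
\label{S1.3}

The \emph{doubled model} has configurations $(\sigma,\sigma')$ and Hamiltonian
$H(\sigma)+H(\sigma')$. On the torus its law is $\nu_L=\mu_L\otimes\mu_L$. We encode the two spins
at $x$ by
\begin{equation}
\label{zdef}
z_x=\tfrac{1-\ii}{2}\,(\sigma_x+\ii\sigma'_x)\in\{1,\ii,-1,-\ii\}.
\end{equation}
Then $\Re z_x=\frac12(\sigma_x+\sigma'_x)$, $z_x^2=\sigma_x\sigma'_x$, and
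\begin{equation}
\label{zid}
\begin{aligned}
z_x\bar z_y&=\tfrac12(\sigma_x\sigma_y+\sigma'_x\sigma'_y)
+\tfrac{\ii}{2}(\sigma'_x\sigma_y-\sigma_x\sigma'_y),\\
z_xz_y&=\tfrac12(\sigma_x\sigma'_y+\sigma'_x\sigma_y)
-\tfrac{\ii}{2}(\sigma_x\sigma_y-\sigma'_x\sigma'_y).
\end{aligned}
\end{equation}
The conjugation $z\mapsto\bar z$ exchanges the two copies, and the rotation $z\mapsto\ii z$ is the
map $(\sigma,\sigma')\mapsto(-\sigma',\sigma)$. We call a function of $z$ \emph{symmetric} when it is
real and invariant under both. By \eqref{even}, $V(\sigma)+V(\sigma')$ is symmetric.

\begin{definition}{\rm\bf [Charges]}\\
A charge is a finitely supported function $q$ on the sites with values in $\Z/4\Z$. Its monomial is
$z^q=\prod_xz_x^{q_x}$, and its total is $\sum_xq_x\in\Z/4\Z$. It is neutral when its total is $0$.
\end{definition}

Every function $w$ of finitely many $z_x$ has a unique Fourier expansion $w=\sum_q\hat w(q)z^q$.
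The rotation multiplies a monomial of total $n$ by $\ii^n$. Consequently, a symmetric function has
only neutral coefficients, and these are real by invariance under conjugation. Likewise, if $f$ is
an even function of $\sigma$, then $f(\sigma)-f(\sigma')$ changes sign under the rotation, so that
\begin{equation}
\label{two}
f(\sigma)-f(\sigma')\mbox{ is a linear combination of monomials of total }2.
\end{equation}

\begin{definition}{\rm\bf [Positive type]}\\
A function $w$ is of positive type when $\hat w(q)\geq 0$ for all $q$.
\end{definition}

Products of functions of positive type are of positive type, and so is $\exp(t\Re z^q)$ for
$t\geq 0$. Summation over all configurations on a finite set picks out one Fourier coefficient, and
hence
\begin{equation}
\label{pos}
w\mbox{ of positive type}\quad\Longrightarrow\quad\sum_zw(z)\,z^q\geq 0\quad\forall\,q.
\end{equation}


\subsection{Discussion}
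\label{S1.4}

{\bf 1.}
Parts (a) and (b) say that there is no first-order transition anywhere in the phase diagram, apart
from the coexistence of $\mu^+_\beta$ and $\mu^-_\beta$. Part (c) excludes in addition a jump of the
magnetization without latent heat. The assumption $d\geq 3$ is used only for (c); the rest of the
proof also works for $d=2$. Some smallness of $V$ is necessary: the model in (e1) has modulated
phases at low temperature when $\kappa>\frac12$ (see \cite{S}), which violates (a). Our
$\varepsilon$ is explicit, see \eqref{epsdef}, but we have not tried to optimize it.

\medskip\noindent
{\bf 2.}
The theorem concerns the order of the transition. It makes no statement about non-periodic Gibbs
measures, about monotonicity of $m$, about the equality of $\beta_*$ and $\beta_c$, or about the
values of the critical exponents.

\medskip\noindent
{\bf 3.}
We first show that the weight of the doubled model is of positive type, and that half of the
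nearest-neighbor coupling suffices for this. The other half is then put to two uses.
\begin{itemize}
\item[(I)]
It absorbs a small extra interaction that favors \emph{negative} values of a given neutral
monomial. Since even this interaction cannot make the expectation negative, no periodic Gibbs measure
of the doubled model gives the monomial a negative real part. On the other hand, putting an ordered
phase in one copy and a disordered phase of different energy in the other makes the mean of $z_xz_y$
purely imaginary for some edge $\{x,y\}$. The product of two distant translates of $z_xz_y$ is then a
neutral monomial with a negative mean.
\item[(II)]
It can be coupled to a gauge field. The diamagnetic inequality bounds the fluctuations of the
current $\Im z_x\bar z_y$. This bound is quadratic in the two-point function, and it takes the place
of the infrared bound.
\end{itemize}
Several ingredients are classical. The identification of two Ising models with a four-state clock
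model goes back to Suzuki \cite{Su}, and cones of functions of positive type to Ginibre \cite{Gi}.
Dunlop \cite{D} used duplicated variables and this kind of positivity to find zero-free regions for
partition functions; our statement for $h\neq 0$ is close to his work. Selecting a phase by a small
perturbation is a standard device of convex analysis \cite{I}. For the diamagnetic inequality on the
lattice see \cite{BFS}. The passage from a differential inequality to (d) follows Glimm and Jaffe
\cite{GJ}.

\medskip
Section~\ref{S2} reduces Theorem~\ref{main} to three propositions, whose proofs occupy
Sections~\ref{S3}--\ref{S5}. Appendix~\ref{App} treats very high and very low temperatures.


\section{Three key propositions and proof of Theorem~\ref{main}}
\label{S2}

We use the following general facts on finite-range interactions with a finite spin space
\cite[Chapters 4 and 14]{G}. Limit points of the torus measures are translation-invariant Gibbs
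measures. Limit points of Gibbs measures at $\beta_n\to\beta$ are Gibbs measures at $\beta$. Every
$\ell$-periodic Gibbs measure is a mixture of $\ell$-ergodic Gibbs measures, and distinct
$\ell$-ergodic measures are mutually singular.

Let $N=r(r+1)^{d-1}$ be the number of translates of $B$ that contain a given edge. Let $|x|$ be the
sup-norm distance from $x$ to $0$, in $\Z^d$ or in $\T_L$. For $h=0$ put
$G_{L,\beta}(x)=\mu_L(\sigma_0\sigma_x)$. The next lemma is standard; see Appendix~\ref{App}.

\begin{lemma}
\label{lem:extreme}
There is a $\beta_0=\beta_0(d,r)>0$ such that the following hold when $2N\|V\|_\infty\leq 1$. For
$\beta\leq\beta_0$ the Gibbs measure is unique for every $h$, and $G_{L,\beta}(x)$ decays exponentially
in $|x|$, uniformly in $L$. For $\beta$ large enough, $m(\beta)>0$.
\end{lemma}

In the three propositions we assume that $\beta\geq\beta_0$ and $\|V\|_\infty\leq\varepsilon$, where
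$\varepsilon=\varepsilon(d,r)\leq 1/(2N)$ is the constant defined in \eqref{epsdef}.

\begin{proposition}
\label{prop:all}
Let $h\geq 0$, and let $\nu$ be a periodic Gibbs measure of the doubled model. Then
\begin{equation}
\label{allpos}
\Re\nu(z^q)\geq 0
\end{equation}
for every neutral charge $q$ when $h=0$, and for every charge $q$ when $h>0$.
\end{proposition}

\begin{proposition}
\label{prop:spec}
There is a $C_1=C_1(d,r)$ with the following property. Let $G$ be a pointwise limit of $G_{L,\beta}$
along a sequence $L\to\infty$, and let $\rho$ be the probability measure on $(\R/2\pi\Z)^d$ with
$G(x)=\int e^{\ii k\cdot x}\rho(dk)$. Then
\begin{equation}
\label{spec}
\rho\big([-s,s]^d\setminus\{0\}\big)\leq C_1s^{(d-2)/2},\qquad 0<s\leq 1.
\end{equation}
\end{proposition}

\begin{proposition}
\label{prop:corr}
Let $h=0$. Then $G_{L,\beta}\geq 0$. For every finite $A\subset\Z^d$ of odd size there is a $C_A$ such
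that, for all large $L$,
\begin{equation}
\label{odd}
|\mu_L(\sigma_A\sigma_{A+x})|\leq C_A\,G_{L,\beta}(x),\qquad x\in\T_L.
\end{equation}
Furthermore, there is a $C_2=C_2(d,r)$ such that
\begin{equation}
\label{diff}
\Big|\frac{\partial}{\partial\beta}G_{L,\beta}(x)\Big|
\leq C_2\sum_{y\in\T_L}G_{L,\beta}(y)\,G_{L,\beta}(x-y),\qquad x\in\T_L.
\end{equation}
\end{proposition}

\noindent
Proposition~\ref{prop:all} limits the number of phases, and Proposition~\ref{prop:spec} prevents
long-range order from appearing abruptly. Proposition~\ref{prop:corr} shows that $m$ detects any
breaking of the spin-flip symmetry, and also controls the susceptibility.

\begin{proof}[Proof of Theorem~\ref{main}]
We split the argument into five steps. For $\beta\leq\beta_0$ part (a) follows from
Lemma~\ref{lem:extreme}, so in the first two steps we take $\beta\geq\beta_0$. By the spin-flip
symmetry we may assume that $h\geq 0$.

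\medskip\noindent
{\bf 1.}
We start from an elementary remark: for $c\in\mathbb{C}$,
\begin{equation}
\label{powers}
\Re c^k\geq 0\quad\forall\,k\in\N\qquad\Longrightarrow\qquad c\in[0,\infty).
\end{equation}
Indeed, if $c\neq 0$ has argument $\phi$ with $0<|\phi|\leq\pi$, then $2^j|\phi|\in(\pi/2,\pi]$ for
some $j\geq 0$.

Let $h=0$, let $\nu$ be an $\ell$-ergodic Gibbs measure of the doubled model, and let $q$ have total
$2$. Let $M_n$ be the average of the translates of $z^q$ by the vectors in $\ell\Z^d\cap[-n,n]^d$.
Then $|M_n|\leq 1$, and $M_n\to\nu(z^q)$ in $L^2(\nu)$ by the ergodic theorem. For every $k\in\N$, the
power $M_n^{2k}$ is a convex combination of neutral monomials. Proposition~\ref{prop:all} therefore
gives
\begin{equation}
\Re\big[\nu(z^q)^{2k}\big]=\lim_{n\to\infty}\Re\nu\big(M_n^{2k}\big)\geq 0.
\end{equation}
By \eqref{powers} we get $\nu(z^q)^2\geq 0$. Hence $\nu(z^q)$ is real, that is,
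$\nu(z^q)=\nu(\bar z^q)$.

Now let $|A|$ be even. By \eqref{two}, the $\nu$-expectation of $\sigma_A-\sigma'_A$ does not change
when $z$ is replaced by $\bar z$. But this replacement reverses the sign of $\sigma_A-\sigma'_A$, and
so $\nu(\sigma_A)=\nu(\sigma'_A)$. By the ergodic decomposition, the same identity holds for every
periodic Gibbs measure of the doubled model. We apply it to $\mu\otimes\mu'$, where $\mu$ and $\mu'$
are periodic Gibbs measures of \eqref{ham}, and obtain
\begin{equation}
\label{evenunique}
\mu(\sigma_A)=\mu'(\sigma_A)\qquad\mbox{whenever }|A|\mbox{ is even}.
\end{equation}

When $h>0$, the same argument applies to every charge $q$ and every power $M_n^k$. It shows that all
$\nu(z^q)$ are real, so that $\nu$ is invariant under the exchange of the two copies. This passes to
$\mu\otimes\mu'$ and gives $\mu=\mu'$, which is the last assertion of (a).

\medskip\noindent
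{\bf 2.}
From here on $h=0$. By \eqref{evenunique}, the even correlations of $\mu_L$ converge to those of any
periodic Gibbs measure. Call the limiting two-point function $G_\beta$. It is non-negative and
satisfies the limiting form of \eqref{odd}.

Let $\mu$ be an $\ell$-ergodic Gibbs measure and $\tilde\mu$ its spin-flip. If $\mu'$ is another
one, then $\mu+\tilde\mu=\mu'+\tilde\mu'$ by \eqref{evenunique}, and mutual singularity forces
$\mu'\in\{\mu,\tilde\mu\}$. In particular, every translate of $\mu$ is $\mu$ or $\tilde\mu$. There
are two cases.

Suppose that $\mu(\sigma_0)\neq 0$. By the ergodic theorem, $\mu(\sigma_0)\mu(\sigma_y)$ is the
Ces\`aro limit of $G_\beta(y+x)$ over $x\in\ell\Z^d$, and so is non-negative. Hence no translate of
$\mu$ equals $\tilde\mu$.

Suppose that $\mu(\sigma_0)=0$. Averaging the limiting form of \eqref{odd} over $x\in\ell\Z^d$, we
find that $\mu(\sigma_A)^2\leq C_A\,\mu(\sigma_0)^2=0$ for all $A$ of odd size. Hence
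$\mu=\tilde\mu$.

In both cases $\mu$ is translation-invariant, and therefore also $1$-ergodic. The pair
$\{\mu,\tilde\mu\}$ is thus the same for all $\ell$. We let $\mu^+_\beta$ be its member with
non-negative magnetization. This proves (a).

\medskip\noindent
{\bf 3.}
Let $\beta_n\to\beta>0$. Every limit point of $\mu^+_{\beta_n}$ is a translation-invariant Gibbs
measure at $\beta$. By (a), the even correlations of $\mu^+_\beta$ are therefore continuous in
$\beta$. Put
\begin{equation}
\label{Udef}
U=\sum_{i=1}^d\sigma_0\sigma_{e_i}+V,
\end{equation}
which is an even function on $B$ whose translates satisfy $H=-\sum_xU_x$. The $\beta$-derivative of
the torus pressure is $\mu_L(U)$. It is bounded, and it converges to the continuous function
$\mu^+_\beta(U)$. Integration in $\beta$ yields (b).

\medskip\noindent
{\bf 4.}
Let $\rho_\beta$ be the spectral measure of $G_\beta$. By Step 3 it is weakly continuous in $\beta$.
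Since $\mu^+_\beta$ is ergodic, $\rho_\beta(\{0\})=m(\beta)^2$. Choose a continuous function
$\phi_s$ with values in $[0,1]$, supported in $[-s,s]^d$, with $\phi_s(0)=1$. By
Proposition~\ref{prop:spec},
\begin{equation}
0\leq\int\phi_s\,d\rho_\beta-m(\beta)^2\leq C_1s^{(d-2)/2}\qquad\forall\,\beta\geq\beta_0.
\end{equation}
Because $d\geq 3$, letting $s\downarrow 0$ exhibits $m^2$ as a uniform limit of continuous functions
on $[\beta_0,\infty)$. On $(0,\beta_0]$ we have $m=0$. Hence $m$ is continuous on $(0,\infty)$.
Lemma~\ref{lem:extreme} gives $0<\beta_c<\infty$, and continuity gives $m(\beta_c)=0$.

If $\beta_n\to\beta$, then every limit point of $\mu^+_{\beta_n}$ is a convex combination of
$\mu^+_\beta$ and $\mu^-_\beta$ with magnetization $m(\beta)$. By (a) it equals $\mu^+_\beta$. This
proves (c).

\medskip\noindent
{\bf 5.}
For $a\geq 0$ put $\chi_L(\beta,a)=\sum_{x\in\T_L}e^{a|x|}G_{L,\beta}(x)$. From \eqref{diff} and the
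triangle inequality we get $|\partial_\beta\chi_L|\leq C_2\chi_L^2$, and therefore
\begin{equation}
\label{lip}
\big|\chi_L(\beta,a)^{-1}-\chi_L(\beta',a)^{-1}\big|\leq C_2|\beta-\beta'|,
\qquad\beta,\beta'\geq\beta_0.
\end{equation}
Let $\mathcal{B}$ be the set of $\beta\geq\beta_0$ such that $\sup_L\chi_L(\beta,a)<\infty$ for some
$a>0$. It contains $\beta_0$ by Lemma~\ref{lem:extreme}. For $\beta\in\mathcal{B}$, the function
$G_\beta$ decays exponentially, $m(\beta)=0$, and
\begin{equation}
\lim_{a\downarrow 0}\lim_{L\to\infty}\chi_L(\beta,a)=\chi(\beta)
\end{equation}
by dominated convergence. Together with \eqref{lip}, this shows that $\mathcal{B}$ then contains every
$\beta'\geq\beta_0$ with $C_2|\beta-\beta'|<1/\chi(\beta)$.

So $\mathcal{B}$ is relatively open in $[\beta_0,\infty)$, and
$\beta_*=\min([\beta_0,\infty)\setminus\mathcal{B})$ exists and lies in $(\beta_0,\beta_c]$. Since
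$\beta_*\notin\mathcal{B}$, we have $(\beta_*-\beta)\chi(\beta)\geq 1/C_2$ for all
$\beta\in[\beta_0,\beta_*)$. Lemma~\ref{lem:extreme} supplies the exponential decay for
$\beta<\beta_0$, and (d) follows.
\end{proof}


\section{Proof of Proposition~\ref{prop:all}}
\label{S3}

Section~\ref{S3.1} derives the proposition from Lemmas~\ref{lem:block}--\ref{lem:factor}, which are
established in Section~\ref{S3.2}.


\subsection{Proof of Proposition~\ref{prop:all} subject to two lemmas}
\label{S3.1}

The first lemma says that, on a finite connected graph, ferromagnetic couplings absorb every small
symmetric interaction.

\begin{lemma}
\label{lem:block}
Consider a finite connected graph with edge set $E$. Let $t\geq t_0>0$, and put
\begin{equation}
\label{deltadef}
\delta(E,t_0)=\frac14\Big(\frac{1-e^{-t_0}}{2}\Big)^{2|E|}.
\end{equation}
Let $F$ be a symmetric function of the $z_x$ on this graph with $\|F\|_\infty\leq\delta(E,t_0)\,t$.
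Then
\begin{equation}
w(z)=\exp\Big\{t\sum_{\{x,y\}\in E}\Re z_x\bar z_y+F(z)\Big\}
\end{equation}
is of positive type. More precisely, its non-neutral coefficients vanish, its neutral coefficients
are strictly positive, and the ratio of any two of the latter is at most $1/(2\delta(E,t_0))$.
\end{lemma}

Let $E(B)$ be the set of edges with both endpoints in $B$, and define
\begin{equation}
\label{epsdef}
\delta_0=\delta\big(E(B),\beta_0/N\big),\qquad
\varepsilon=\frac{\delta_0}{2N},\qquad K=\frac{1}{2\delta_0}.
\end{equation}

\begin{lemma}
\label{lem:factor}
Let $\beta\geq\beta_0$ and $\|V\|_\infty\leq\varepsilon$. Then
\begin{equation}
\label{factor}
\nu_L(z)\propto\prod_xW_x(z)\;\prod_{\{x,y\}}e^{\beta\Re z_x\bar z_y}\;\prod_xe^{2\beta h\Re z_x},
\end{equation}
where the $W_x$ are the translates of a positive function $W$ on $B$. The non-neutral coefficients of
$W$ vanish, and its neutral coefficients are strictly positive with ratios at most $K$.
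\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:all}]
Let $\nu$ be $\ell$-periodic, and let $q$ be as in the statement. Choose a cube $B'$ that contains
the support of $q$. For $L$ a large multiple of $\ell$, put
\begin{equation}
S(z)=\sum_{x\in\ell\Z^d/L\Z^d}\Re z^{q(\cdot-x)}.
\end{equation}

\medskip\noindent
{\bf 1.}
We claim that there is a $u_0>0$, not depending on $L$, such that $\nu_L(z)e^{-uS(z)}$ is of positive
type for all $u\in[0,u_0]$.

Let $h=0$, so that $q$ is neutral and $F=-u\Re z^q$ is symmetric. Apply Lemma~\ref{lem:block} to the
cube $B'$ with $t=t_0=\beta/|B'|$. It shows that, for $u\leq u_0=\delta(E(B'),t)\,t$, the function
\begin{equation}
\label{borrow}
\exp\Big\{t\sum_{\{x,y\}\in E(B')}\Re z_x\bar z_y-u\Re z^q\Big\}
\end{equation}
is of positive type. Each edge lies in at most $|B'|$ translates of $B'$. Hence, by \eqref{factor},
$\nu_Le^{-uS}$ is proportional to a product of the $W_x$, of translates of \eqref{borrow}, and of
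factors $\exp(t'\Re z_x\bar z_y)$ with $t'\geq 0$. All of these are of positive type.

Let $h>0$. Apply Lemma~\ref{lem:block} to the star graph that joins an extra vertex $g$ to each site
of $B'$, with $t=t_0=2\beta h/|B'|$ and $F=-u\Re(z^qz_g^{-n})$, where $n$ is the total of $q$. Setting
$z_g=1$ preserves positive type, and so
\begin{equation}
\exp\Big\{t\sum_{x\in B'}\Re z_x-u\Re z^q\Big\}
\end{equation}
is of positive type for small $u\geq 0$. We conclude as before, now drawing on the last product in
\eqref{factor}.

\medskip\noindent
{\bf 2.}
By Step 1 and \eqref{pos},
\begin{equation}
\frac{d}{du}\,\nu_L\big(e^{-uS}\big)=-\nu_L\big(Se^{-uS}\big)\leq 0,\qquad u\in[0,u_0],
\end{equation}
and therefore $\nu_L(e^{-u_0S})\leq 1$.

Identify $\T_L$ with the box $\{0,\ldots,L-1\}^d$. The Hamiltonian in this box, with any boundary
condition, differs from the torus Hamiltonian by $O(L^{d-1})$. Since $\nu$ is a Gibbs measure, its
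marginal on the box is at most $e^{CL^{d-1}}\nu_L$, with $C$ not depending on $L$. Jensen's inequality
now gives
\begin{equation}
\label{jensen}
e^{-u_0\nu(S)}\leq\nu\big(e^{-u_0S}\big)\leq e^{CL^{d-1}}\nu_L\big(e^{-u_0S}\big)\leq e^{CL^{d-1}}.
\end{equation}
Only $O(L^{d-1})$ terms of $S$ wrap around the torus, so that
$\nu(S)=(L/\ell)^d\Re\nu(z^q)+O(L^{d-1})$. Insert this into \eqref{jensen} and let $L\to\infty$ to
arrive at \eqref{allpos}.
\end{proof}


\subsection{Proof of Lemmas~\ref{lem:block}--\ref{lem:factor}}
\label{S3.2}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Abbreviate $\delta=\delta(E,t_0)\leq\frac14$. Because $w$ is symmetric, its non-neutral coefficients
vanish and its neutral coefficients are real. The function $F$ takes the same value on the four
constant configurations. After multiplying $w$ by a positive constant, we may therefore write
$w=w_0e^{F_0}$, where
\begin{equation}
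w_0(z)=\prod_{\{x,y\}\in E}e^{-t(1-\Re z_x\bar z_y)},
\end{equation}
$F_0$ vanishes on the constant configurations, and $\|F_0\|_\infty\leq 2\delta t$.

For $\zeta\in\{1,\ii,-1,-\ii\}$ and $v=e^{-t}$,
\begin{equation}
e^{-t(1-\Re\zeta)}=\frac{(1+v)^2}{4}+\frac{1-v^2}{4}\,(\zeta+\zeta^3)+\frac{(1-v)^2}{4}\,\zeta^2.
\end{equation}
Each of the four coefficients is at least $(1-e^{-t_0})^2/4$. By removing the leaves of a spanning
tree one at a time, every neutral monomial can be written as a product of powers of the $z_x\bar z_y$
with $\{x,y\}\in E$. Hence $\hat w_0(q)\geq 4\delta$ for all neutral $q$.

On constant configurations $w=w_0=1$. On all others $w_0\leq e^{-t}$, because the graph is connected.
It follows that $0<w\leq 1$ and
\begin{equation}
\|w-w_0\|_\infty\leq e^{-t}\big(e^{2\delta t}-1\big)\leq 2\delta t\,e^{-t/2}\leq 2\delta.
\end{equation}
A Fourier coefficient is bounded by the sup-norm, and so $2\delta\leq\hat w(q)\leq 1$ for all neutral
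$q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
By \eqref{zid}, the exponent $-\beta H(\sigma)-\beta H(\sigma')$ equals
\begin{equation}
2\beta\sum_{\{x,y\}}\Re z_x\bar z_y+\beta\sum_x\big[V_x(\sigma)+V_x(\sigma')\big]
+2\beta h\sum_x\Re z_x.
\end{equation}
Since each edge lies in exactly $N$ translates of $B$, we obtain \eqref{factor} with
\begin{equation}
W(z)=\exp\Big\{\frac{\beta}{N}\sum_{\{x,y\}\in E(B)}\Re z_x\bar z_y
+\beta\big[V(\sigma)+V(\sigma')\big]\Big\}.
\end{equation}
The function $F=\beta[V(\sigma)+V(\sigma')]$ is symmetric, and
$\|F\|_\infty\leq 2\beta\varepsilon=\delta_0\beta/N$. So Lemma~\ref{lem:block} applies with
$t=\beta/N$ and $t_0=\beta_0/N$.
\end{proof}


\section{Proof of Proposition~\ref{prop:spec}}
\label{S4}

Throughout this section $h=0$. The proposition is a consequence of a bound on the current between the
two copies, which is stated and used in Section~\ref{S4.1} and proved in Section~\ref{S4.2}.


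\subsection{Proof of Proposition~\ref{prop:spec} subject to a further lemma}
\label{S4.1}

For a fixed direction $i\in\{1,\ldots,d\}$, put
\begin{equation}
\label{jdef}
j_x=\Im z_x\bar z_{x+e_i}=\tfrac12\big(\sigma'_x\sigma_{x+e_i}-\sigma_x\sigma'_{x+e_i}\big).
\end{equation}

\begin{lemma}
\label{lem:dia}
For every $a\colon\T_L\to\R$,
\begin{equation}
\label{dia}
\nu_L\Big(\Big[\sum_xa_xj_x\Big]^2\Big)\leq\frac1\beta\sum_xa_x^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
The two copies are independent under $\nu_L$. Along the given sequence, $\nu_L(j_xj_{x+y})$ therefore
converges to
\begin{equation}
\tfrac12\big[G(y)^2-G(y+e_i)G(y-e_i)\big]
=\tfrac12\iint e^{\ii(k+l)\cdot y}\,[1-\cos(k_i-l_i)]\,\rho(dk)\rho(dl),
\end{equation}
where we have symmetrized in $k$ and $l$. For finitely supported $a\colon\Z^d\to\R$ with
$\hat a(k)=\sum_xa_xe^{\ii k\cdot x}$, Lemma~\ref{lem:dia} thus gives
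\begin{equation}
\label{quad}
\iint|\hat a(k+l)|^2\,[1-\cos(k_i-l_i)]\,\rho(dk)\rho(dl)\leq\frac2\beta\sum_xa_x^2.
\end{equation}

Let $Q_s=[-s,s]^d$ with $0<s\leq 1$. Take for $a$ the indicator of $\{-n,\ldots,n\}^d$ with
$n=\lfloor 1/(2ds)\rfloor$. This cube has $M\geq(2ds)^{-d}$ sites. For $k,l\in Q_s$ and $x$ in the cube
we have $|(k+l)\cdot x|\leq 1$, and hence $|\hat a(k+l)|\geq M\cos 1\geq M/2$. Also
$1-\cos u\geq u^2/3$ for $|u|\leq 2$. Restricting \eqref{quad} to $Q_s\times Q_s$ and summing over
$i$, we obtain
\begin{equation}
\label{second}
\iint_{Q_s\times Q_s}\|k-l\|_2^2\,\rho(dk)\rho(dl)\leq\frac{24d}{\beta M}
\leq\frac{24d\,(2ds)^d}{\beta_0}.
\end{equation}
Because $G$ is real, $\rho$ is invariant under $k\mapsto-k$. The left-hand side of \eqref{second}
therefore equals
\begin{equation}
2\rho(Q_s)\int_{Q_s}\|k\|_2^2\,\rho(dk)\geq\frac{s^2}{2}\,\rho(Q_s\setminus Q_{s/2})^2.
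\end{equation}
Consequently,
\begin{equation}
\rho(Q_s\setminus Q_{s/2})\leq\big[48d\,(2d)^d/\beta_0\big]^{1/2}\,s^{(d-2)/2}.
\end{equation}
Replace $s$ by $2^{-j}s$ and sum over $j\geq 0$. The series converges since $d\geq 3$, and
\eqref{spec} follows.
\end{proof}


\subsection{Proof of Lemma~\ref{lem:dia}}
\label{S4.2}

\begin{proof}
Orient each edge $e$ of $\T_L$ in the positive coordinate direction, say from $x$ to $y$, and put
$\zeta_e=z_x\bar z_y$. Let $a_e=a_x$ when $y=x+e_i$, and $a_e=0$ otherwise. For $u\in\R$ define the
real number
\begin{equation}
Z(u)=\sum_z\prod_xW_x(z)\prod_e\exp\big\{\beta\Re(e^{\ii ua_e}\zeta_e)\big\}.
\end{equation}
Expand each exponential in powers of $e^{\ii ua_e}\zeta_e$ and its conjugate. Since $\prod_xW_x$ is of
positive type, \eqref{pos} shows that
\begin{equation}
Z(u)=\sum_nb_n\exp\Big\{\ii u\sum_en_ea_e\Big\},
\end{equation}
where $n$ runs over the integer-valued functions on the edges, and the $b_n$ are non-negative and
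summable. Hence $Z(u)\leq Z(0)$ for all $u$, and so $Z''(0)\leq 0$. By \eqref{factor},
\begin{equation}
\frac{Z''(0)}{Z(0)}=\beta^2\,\nu_L\Big(\Big[\sum_ea_e\Im\zeta_e\Big]^2\Big)
-\beta\sum_ea_e^2\,\nu_L(\Re\zeta_e).
\end{equation}
As $\Re\zeta_e\leq 1$, this gives \eqref{dia}.
\end{proof}


\section{Proof of Proposition~\ref{prop:corr}}
\label{S5}

Again $h=0$. All three assertions come from the following comparison of monomials.

\begin{lemma}
\label{lem:move}
Let $q$ be a charge on $\T_L$, and let $q'$ be a neutral charge supported in $y+B$ for some $y$. Then
\begin{equation}
\label{move}
0\leq\nu_L(z^{q+q'})\leq K\,\nu_L(z^q).
\end{equation}
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{pos} and Lemma~\ref{lem:factor}. The coefficient of $z^{q''}$ in
$(K-z^{q'})W_y$ is $K\hat W_y(q'')-\hat W_y(q''-q')$. By Lemma~\ref{lem:factor}, this is non-negative
when $q''$ is neutral and zero otherwise. So $(K-z^{q'})W_y$ is of positive type, and hence so is
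$(K-z^{q'})\nu_L(z)$. Another application of \eqref{pos} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
{\bf 1.}
By \eqref{zid}, $G_{L,\beta}(x)=\Re\nu_L(z_0\bar z_x)$, which is non-negative by Lemma~\ref{lem:move}.

\medskip\noindent
{\bf 2.}
For every $X\subseteq\T_L$ we have $\mu_L(\sigma_X)^2=\nu_L(\prod_{x\in X}z_x^2)$. If $\{y,y'\}$ is an
edge, then $z_y^2z_{y'}^2$ is a neutral monomial supported in a translate of $B$. So
Lemma~\ref{lem:move} gives
\begin{equation}
\label{edge}
\mu_L(\sigma_X\sigma_y\sigma_{y'})^2\leq K\mu_L(\sigma_X)^2.
\end{equation}
When $|A|$ is odd, $\sigma_0\sigma_A$ is a product of finitely many edge variables $\sigma_y\sigma_{y'}$,
say $n$ of them. Then $\sigma_A\sigma_{A+x}$ is $\sigma_0\sigma_x$ times a product of $2n$ edge
variables. Iterating \eqref{edge}, we obtain \eqref{odd} with $C_A=K^n$.

\medskip\noindent
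{\bf 3.}
Recall \eqref{Udef} and put $D_y=U_y(\sigma)-U_y(\sigma')$. The derivative of $G_{L,\beta}(x)$ is the
covariance of $\sigma_0\sigma_x$ and $\sum_yU_y$. Writing it with two copies and using \eqref{zid}, we
get
\begin{equation}
\label{cov}
\frac{\partial}{\partial\beta}G_{L,\beta}(x)
=\frac12\sum_y\nu_L\big([\sigma_0\sigma_x-\sigma'_0\sigma'_x]\,D_y\big)
=-\sum_y\Im\nu_L(z_0z_xD_y).
\end{equation}
By \eqref{two}, $D_y$ is a linear combination of at most $4^{|B|}$ monomials of total $2$ supported in
$y+B$, with coefficients of modulus at most $2(d+1)$. Each of these monomials is $z_y^2$ times a
neutral monomial supported in $y+B$. Lemma~\ref{lem:move} therefore yields
\begin{equation}
\label{last}
|\nu_L(z_0z_xD_y)|\leq C_2\,\nu_L(z_0z_xz_y^2),\qquad C_2=2(d+1)4^{|B|}K.
\end{equation}
Finally, $\nu_L(z_0z_xz_y^2)$ is real, and by \eqref{zid} it equals
\begin{equation}
\tfrac12\,\nu_L\big([\sigma_0\sigma'_x+\sigma'_0\sigma_x]\,\sigma_y\sigma'_y\big)
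=G_{L,\beta}(y)\,G_{L,\beta}(x-y).
\end{equation}
With \eqref{cov} and \eqref{last} this proves \eqref{diff}.
\end{proof}


\appendix

\section{Proof of Lemma~\ref{lem:extreme}}
\label{App}

\begin{proof}
{\bf 1.}
Given all other spins, the log-odds of $\sigma_x=1$ are $2\beta(h+\phi_x)$. Here $\phi_x$ depends only
on the spins within distance $r$ of $x$, and $|\phi_x|\leq 2d+|B|$ because $\|V\|_\infty\leq 1$.
Changing one of these spins changes the conditional probability by at most $\beta(2d+|B|)$. Put
\begin{equation}
\beta_0=\big[2(2r+1)^d(2d+|B|)\big]^{-1}.
\end{equation}
For $\beta\leq\beta_0$, Dobrushin's interdependence matrix has range $r$, and its row and column sums
are at most $\frac12$, on $\Z^d$ and on every torus. Dobrushin's uniqueness theorem and the accompanying
covariance estimate \cite[Chapter 8]{G} give uniqueness, and bound the covariance of $\sigma_0$ and
$\sigma_x$ by $Ce^{-c|x|}$ with $C,c>0$ depending only on $d$ and $r$. On the torus with $h=0$ this
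covariance is $G_{L,\beta}(x)$.

\medskip\noindent
{\bf 2.}
Take $h=0$ and plus boundary conditions outside a box. If $\sigma_x=-1$, then $x$ is enclosed by a
Peierls contour $\gamma$, all of whose $|\gamma|$ faces separate opposite spins. Flip every spin enclosed
by $\gamma$. This lowers the nearest-neighbor energy by $2|\gamma|$. By \eqref{even}, it changes $V_y$
only when $y+B$ contains an edge crossed by $\gamma$, so it changes $\sum_yV_y$ by at most
$2N\|V\|_\infty|\gamma|\leq|\gamma|$. Hence $\gamma$ occurs with probability at most
$e^{-\beta|\gamma|}$.

The number of contours of size $n$ around $x$ is at most $C^n$ \cite[Chapter 3]{FV}. For large $\beta$
the probability of $\sigma_x=-1$ is therefore at most $\frac14$, uniformly in $x$ and in the box. Taking
a limit point and averaging over translations, we obtain a translation-invariant Gibbs measure with
magnetization at least $\frac12$.
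\end{proof}


\end{document}
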